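\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Real multipliers of rational maps\\ are exponentially rare}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Eremenko and van Strien \cite{ES} proved that if all repelling cycles of a
rational map have real multipliers, then the map is a Latt\`es map or its
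Julia set lies in a circle. For every other map their theorem produces
non-real multipliers, but it does not tell how common these are.
We show that the arguments of the multipliers become uniformly distributed,
at an exponential rate. No assumption is made on the critical orbits.

Let $f$ be a rational map of degree $d\ge2$, with Julia set $J$ and measure
of maximal entropy $\mu$. We denote by $\Rep_n$ the set of repelling fixed
points of $f^n$, and by $\lambda_n(x)$ the multiplier of $f^n$ at
$x\in\Rep_n$. For a function $\varphi$ on $\bar\C$ we put
$\|\varphi\|=\sup|\varphi|+\Lip\varphi$, where the Lipschitz constant refers
to the spherical metric.

\begin{thm}\label{t1}
Suppose that $f$ is not a Latt\`es map and that $J$ is not contained in a
circle. Then there exist $C,\delta>0$ such that
$$\Bigg|\,\frac1{d^n}\sum_{\substack{x\in\Rep_n\\ \arg\lambda_n(x)\in I}}
\varphi(x)-\frac{|I|}{2\pi}\int\varphi\,d\mu\,\Bigg|
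\le Ce^{-\delta n}\|\varphi\|$$
for every $n\ge1$, every arc $I\subset\R/2\pi\Z$ and every Lipschitz
function $\varphi$.
\end{thm}

Taking $\varphi=1$ and arcs which consist of one point, we obtain:

\begin{cor}\label{c1}
Let $f$ be a rational map of degree $d\ge 2$ such that
$$\limsup_{n\to\infty}\frac1n\log\#\{x\in\Rep_n:\lambda_n(x)\in\R\}=\log d.$$
Then $f$ is a Latt\`es map or $J$ is contained in a circle.
\end{cor}

So the conclusion of \cite[Theorem 1]{ES} already holds if, for infinitely
many $n$, a proportion $e^{-o(n)}$ of the points of period $n$ have real
multipliers. This includes the local version stated in \cite{ES}, because
an open set which meets $J$ contains a positive proportion of these points.
The real line can also be replaced by any algebraic curve:

\begin{thm}\label{t2}
Under the assumptions of Theorem~\ref{t1} there exist $C,\delta>0$ such that
$$\#\{x\in\Rep_n:\lambda_n(x)\in\Gamma\}\le C\,m\,e^{-\delta n}d^n$$
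for every $n\ge1$ and every real algebraic curve
$\Gamma\subset\C=\R^2$ of degree $m\ge 1$.
\end{thm}

Both theorems come from an estimate for character sums. The characters of
$\C^*$ are
$$\chi_\xi(z)=\exp\big(i\Re(\xi\log z)\big),\qquad \xi\in\R+i\Z .$$
For $\xi=b-il$ this is $|z|^{ib}(z/|z|)^l$.

\begin{thm}\label{t3}
Under the assumptions of Theorem~\ref{t1} there exist $C,\delta>0$ such that
$$\bigg|\frac1{d^n}\sum_{x\in\Rep_n}\varphi(x)\,\chi_\xi(\lambda_n(x))\bigg|
\le C|\xi|e^{-\delta n}\|\varphi\|$$
for all $n\ge1$, all $\xi\in\R+i\Z$ with $|\xi|\ge1$, and all Lipschitz
functions $\varphi$.
\end{thm}

\noindent
{\em Remarks.} The closest earlier results concern {\em hyperbolic} maps
whose Julia set is not contained in a circle. For these, Oh and Winter
\cite{OW} proved equidistribution of the arguments with a power saving,
the cycles being ordered by the modulus of the multiplier. Sharp and
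Stylianou \cite{SS} treated cycles ordered by period, and He and Nie
\cite{HN} studied short arcs; see also \cite{OS}. These works rest on the
uniform expansion of $f$ on $J$. Our theorems allow critical points in $J$,
indifferent cycles, Herman rings and the case $J=\bar\C$. For arbitrary
maps we know of no earlier proof even that the proportion of real
multipliers tends to zero.

The rigidity theorems of Ji and Xie \cite{JX}, Huguin \cite{Hu}, Ji, Xie and
Zhang \cite{JXZ}, and Zhang \cite{Zh} do apply to arbitrary maps. They
exclude arithmetic constraints on the multipliers or their moduli, and do
not concern the distribution of the arguments. The case of
Theorem~\ref{t1} in which $I$ is the whole circle is known
\cite{DDK,GV}.

Neither of the two exceptions in Theorem~\ref{t1} can be dropped, and
$\delta$ cannot be chosen independently of $f$, even for quadratic
polynomials. See the examples in Section~2.

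The proof has three parts. First we cut a random backward orbit into
independent pieces, each given by a univalent branch on one fixed disc.
The cutting imitates the regeneration times of Sznitman and Zerner
\cite{SZ}; inducing schemes for arbitrary rational maps were constructed
earlier in \cite{SUZ}. Next we apply the method of Dolgopyat \cite{Do} to
the resulting infinite system of contractions. The non-degeneracy which this
method requires is obtained from the Poincar\'e function, following
\cite{ES}. The doubling property used in \cite{OW} is replaced by a large
deviation argument, an idea which appears in another setting in \cite{TZ}.
Finally we pass from preimages to periodic points by means of inverse
branches on small squares, in the spirit of \cite{Ly,DDK}.

Theorems \ref{t3} and \ref{t1} are proved in Section~1. Section~2 contains
the proof of Theorem~\ref{t2} and the examples.

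\section{Proof of Theorems \ref{t1} and \ref{t3}}

Throughout this section $f$ satisfies the assumptions of Theorem~\ref{t1}.
The letters $C$ and $\delta$ denote positive constants which depend only on
$f$ and may change from line to line. Diameters are taken in the spherical
metric $|dz|/(1+|z|^2)$. By a {\em branch} of $f^{-j}$ on a disc we mean a
holomorphic map $g$ of this disc to $\bar\C$ with $f^j\circ g=\mathrm{id}$.
Branches are univalent, and distinct branches of $f^{-j}$ have disjoint
images. The set $\V_j$ of critical values of $f^j$ has at most $(2d-2)j$
points.

Besides the Koebe theorems and the basic properties of Julia sets, we use
three known facts.

\medskip\noindent
(A) (Ritt \cite{Ri}; see \cite[Lemma 2]{ES}.) If the Poincar\'e function of
a rational map at a repelling fixed point is periodic, then the map is a
Latt\`es map, or is conjugate to a power map or, up to sign, to a Chebyshev
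polynomial.

\medskip\noindent
(B) (\cite{ES}; \cite[Theorem 2]{BE}.) If a non-empty relatively open
subset of the Julia set lies in a smooth curve, then the Julia set lies in a
circle.

\medskip\noindent
(C) (See \cite[Chapter 1]{DS}.) The support of $\mu$ is $J$. There is
$\alpha\in(0,1]$ such that spherical discs of radius $r$ have measure at
most $Cr^\alpha$. Moreover $\mu$ is exponentially mixing: there is
$\delta_0\in(0,\log d]$ such that for all Lipschitz functions $\varphi$,
$$\int\bigg|\frac1{d^n}\sum_{f^n(y)=x}\varphi(y)-\int\varphi\,d\mu\bigg|
\,d\mu(x)\le Ce^{-\delta_0n}\|\varphi\| .$$

\subsection{The linearizing map and three inverse branches}

Only finitely many cycles meet $\bigcup_j\V_j$. We choose a repelling
periodic point outside this set, and conjugate $f$ so that it is $0$. Let
$k_0$ be its period and $\lambda$ its multiplier. Let $\Psi\colon\C\to\bar\C$
be the Poincar\'e function:
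$$\Psi(\lambda z)=f^{k_0}(\Psi(z)),\qquad\Psi(0)=0,\qquad\Psi'(0)=1.$$
Put $Z=\Psi^{-1}(0)$. Since $\Psi(z)=f^{k_0j}(\Psi(\lambda^{-j}z))$ and
$0\notin\bigcup_j\V_j$, the set $Z$ contains no critical point of $\Psi$.
For $Q\in Z$ let $S_Q$ be the local inverse of $\Psi$ with $S_Q(0)=Q$.
We write $\N g=g''/g'$, so that $\N(g\circ h)=(\N g\circ h)h'+\N h$.

\begin{lemma}\label{l1}
There exist $Q_1,Q_2\in Z$, linearly independent over $\R$, such that
$$\kappa:=\N S_{Q_1}(0)-\N S_0(0)\ne0 .$$
\end{lemma}

\begin{proof}
We have $\lambda Z\subset Z$. A point $z$ belongs to
$\bigcup_{j\geq 0}\lambda^{-j}Z$ exactly when $\Psi(z)$ is an iterated
preimage of $0$ under $f^{k_0}$. These preimages are dense in the perfect
set $J$, so $Z\neq\{0\}$. If $Z$ were contained in a line through $0$, then
$\lambda$ would be real, and the part of $J$ near $0$ would lie in the image
of a segment under $\Psi$. This is excluded by (B). So $Z$ spans $\R^2$, and
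it is enough to find $Q_1$ with $\kappa\ne0$.

Take $Q\in Z\setminus\{0\}$ and put $T=S_Q\circ\Psi$ near $0$. Then
$\Psi\circ T=\Psi$. Suppose that $T(z)=az+Q$. Applying $f^{k_0}$ to the
identity $\Psi(az+Q)=\Psi(z)$ gives
$$\Psi(a\lambda z+\lambda Q)=\Psi(\lambda z)=\Psi(a\lambda z+Q),$$
so $\Psi$ has the period $(\lambda-1)Q$. By (A), either $J$ lies in a circle,
or $f^{k_0}$ is a Latt\`es map, and then so is $f$ \cite{Mi2}. Both are
excluded. Therefore $\N T\not\equiv0$.

If $\N T(0)\ne0$, put $T_1=T$. Otherwise put
$T_1(z)=\lambda^jT(\lambda^{-j}T(z))$ with $j$ large. Then
$\Psi\circ T_1=\Psi$, and
$\N T_1(0)=\N T(\lambda^{-j}Q)\,\lambda^{-j}T'(0)\ne0$ because the zeros of
$\N T$ are isolated. In both cases $Q_1=T_1(0)$ belongs to $Z$ and
$S_{Q_1}=T_1\circ S_0$. Hence $\kappa=\N T_1(0)\ne0$.
\end{proof}

We put $Q_0=0$ and $S_i=S_{Q_i}$ for $i=0,1,2$.

\begin{lemma}\label{l2}
There are arbitrarily small discs centered at $0$ with the following
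property. For all $j\geq1$ and $0<\eta\le1$, at most $Cj^2\eta^{-2}$
branches of $f^{-j}$ on the disc have image of diameter greater than $\eta$.
Here $C$ depends on the disc.
\end{lemma}

\begin{proof}
Put $\rho_j(z)=\sum_{f^j(y)=z}\big(|(f^j)'(y)|(1+|y|^2)\big)^{-2}$. The
integral of $\rho_j$ over the plane is the area of the sphere. So for almost
every $r>0$ we have
$$\sum_j j^{-2}\int_{|z|=r}\rho_j(z)\,|dz|<\infty,$$
and the circle $|z|=r$ misses all $\V_j$. Take such an $r$, so small that
the disc $|z|\le r$ misses some cycle $Y$ of period at least $2$. Every
branch $g$ of $f^{-j}$ on $|z|<r$ extends across the circle. Let $l(g)$ be
the spherical length of the image of the circle. By the Cauchy--Schwarz
inequality, $\sum_gl(g)^2\le Cj^2$.

The image of the circle lies in a spherical disc of diameter $l(g)$. If
$l(g)<\diam Y$, the complement of this disc contains a point of $Y$. As $g$
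omits $Y$, the whole image of $g$ then lies in this disc. The lemma follows.
\end{proof}

We fix such a disc, so small that it misses $\V_4$ and that $S_0,S_1,S_2$
are univalent near its closure. After rescaling the variable of $f$ and that
of $\Psi$ by the same factor, we may assume that it is the unit disc $\D$.

We now choose three parameters. The first is a small number
$\tau\in(0,1/100]$. It depends only on $\kappa,Q_1,Q_2$, and is specified in
the proof of Lemma~\ref{l6}. The other two are $\epsilon\in(0,\tau]$ and a
large integer $m_0$. Put
$$B=\{|z|<\epsilon\},\quad B'=\{|z|<\epsilon/2\},\quad
N=k_0m_0,\quad F=f^N,\quad D=d^N,\quad \Lambda=\lambda^{m_0},$$
$$h_i(z)=\Psi(S_i(z)/\Lambda),\qquad i=0,1,2 .$$
The $h_i$ are branches of $F^{-1}$ on $\D$, and $\Lambda h_i\to S_i$
uniformly near $\bar\D$ as $m_0\to\infty$. So we can fix $\epsilon$ such
that for all large $m_0$ and all $z\in B$,
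\begin{equation}\label{e1}
\begin{gathered}
|\Lambda|^{-1}\le\tau,\qquad |h_i'(z)|\le\tau,\qquad
|\Lambda h_i(z)-Q_i|\le\tau,\\
|\N h_1(z)-\N h_0(z)-\kappa|\le\tau .
\end{gathered}
\end{equation}
For large $m_0$ the $h_i$ are distinct, and also
\begin{equation}\label{e2}
h_i(0)\in B',\qquad\diam h_i(\D)\le\epsilon/4,\qquad F(B')\supset J .
\end{equation}
We fix $m_0$ so large that these properties and Lemma~\ref{l3} below hold.

\subsection{Cutting a backward orbit into independent pieces}

Let $\G_j$ be the set of branches $g$ of $F^{-j}$ on $\D$ such that
$$\diam F^{j-i}(g(\D))\le\epsilon/4\qquad\text{for }1\le i\le j .$$
In particular $\G_0=\{\mathrm{id}\}$. Three properties follow at once from
the definition. If $j\geq 1$ and $g\in\G_j$, then $F\circ g\in\G_{j-1}$. If
in addition $g(0)\in B'$, then $g(\D)\subset B$. Finally,
\begin{equation}\label{e3}
p\in\G_t,\quad p(\D)\subset\D,\quad g\in\G_j\quad\Longrightarrow\quad
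g\circ p\in\G_{t+j}.
\end{equation}

A {\em random backward orbit} of $x_0\in J$ is obtained by choosing
$x_{j+1}$ uniformly among the $D$ preimages of $x_j$ under $F$, counted with
multiplicity. If $x_0\in\D$, then the probability that $x_j=g(x_0)$ for some
$g\in\G_j$ equals
$$q_j:=D^{-j}\#\G_j .$$
It does not depend on $x_0$, and it is non-increasing in $j$.

\begin{lemma}\label{l3}
If $m_0$ is large, then $q:=\lim q_j\ge1/2$ and
$q_j-q_{j+1}\le C2^{-j}$.
\end{lemma}

\begin{proof}
Let $d^j\beta_j$ be the number of all branches of $f^{-j}$ on $\D$. Then
$\beta_j=1$ for $j\le4$. The images of these branches are disjoint, so at
most $2d-2$ of them contain a critical value of $f$. Each of the others
gives $d$ branches of $f^{-j-1}$. Hence
$0\le\beta_j-\beta_{j+1}\le(2d-2)d^{-j}$, and
$\lim\beta_j\ge1-2d^{-3}\ge3/4$. By Lemma~\ref{l2},
$$q_j-q_{j+1}\le(\beta_{jN}-\beta_{(j+1)N})
+C\epsilon^{-2}(j+1)^2N^2d^{-(j+1)N},$$
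with $C$ independent of $N$. The first terms on the right sum to at most
$1/4$. The sum of the second terms tends to $0$ as $N\to\infty$. Both
assertions follow.
\end{proof}

Along a backward orbit we define {\em trials}, which start at times $T_i$
and end at times $E_i$. Put $E_0=0$. If $E_{i-1}<\infty$, let $T_i$ be the
first time $t>E_{i-1}$ with $x_t\in B'$. The trial {\em survives until}
time $m\geq T_i$ if
$$x_m=g(x_{T_i})\quad\text{for some }g\in\G_{m-T_i}.$$
Let $E_i\le\infty$ be the first time until which it does not survive. If
$E_i=\infty$ there are no further trials. We call the finite $T_i$
{\em trial times}. Whether $t$ is a trial time depends only on
$x_0,\dots,x_t$.

\begin{lemma}\label{l4}
There is $s>0$ such that for all $x_0\in J$ and $m\geq0$:

\noindent
{\rm(i)} the probability that $m$ is a trial time is at most $Ce^{-sm}$;

\noindent
{\rm(ii)} at most one trial starts at a time $t\le m$ and survives until
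$m$, and the probability that there is no such trial is at most $Ce^{-sm}$.
\end{lemma}

\begin{proof}
By (\ref{e2}), each step lands in $B'$ with conditional probability at least
$1/D$. So, given the orbit up to time $E_{i-1}<\infty$, the waiting time
$T_i-E_{i-1}$ is dominated by a geometric random variable $X$ with parameter
$1/D$. Given the orbit up to time $T_i$, we have $E_i-T_i=j$ with
probability $q_{j-1}-q_j$. Put
$$a=\mathbb E\,e^{sX},\qquad b=\sum_{j\ge1}e^{sj}(q_{j-1}-q_j).$$
As $s\to0$ we have $a\to1$ and, by Lemma~\ref{l3}, $b\to1-q\le1/2$. Fix $s$
with $ab<1$. Then $\mathbb E(e^{sT_i};\,T_i<\infty)\le a(ab)^{i-1}$.
Summing over $i$, we see that the probability that some trial time is at
least $m$ is at most $Ce^{-sm}$. This gives (i).

If a trial survives until $m$, the next one starts after $m$. If no trial
that starts by time $m$ survives until $m$, then almost surely there is a
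trial time greater than $m$. This gives (ii).
\end{proof}

Each $g\in\G_t$ determines the backward orbit $x_j=F^{t-j}(g(0))$,
$0\le j\le t$, of the point $0$. Let $\A_t$ be the set of those $g\in\G_t$
for which $t$ is a trial time of this orbit. The elements of
$\A=\bigcup_{t\geq1}\A_t$ will be called {\em letters}. For $p\in\A_t$ we
put $t(p)=t$ and $w_p=D^{-t}$. Every letter maps $\D$ univalently into $B$.
By (\ref{e2}), the branches $h_0,h_1,h_2$ are letters, of weight $w:=1/D$.

\begin{lemma}\label{l5}
For $m\geq0$, the compositions $g\circ p$ with $p\in\A$, $t(p)\le m$ and
$g\in\G_{m-t(p)}$ are distinct elements of $\G_m$. They exhaust $\G_m$
except for at most $Ce^{-sm}D^m$ elements. Moreover,
\begin{equation}\label{e4}
\sum_{p\in\A_t}w_p\le Ce^{-st},\qquad\sum_{p\in\A}w_p=1 .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{e3}) we have $g\circ p\in\G_m$. In the corresponding orbit of $0$,
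a trial starts at time $t(p)$ and survives until $m$. This determines
$t(p)$, hence $p$ and $g$.

Conversely, let $G\in\G_m$, and suppose that in its orbit a trial starts at
$t\le m$ and survives until $m$. Then $p=F^{m-t}\circ G\in\A_t$, and
$G(0)=g(p(0))$ for some $g\in\G_{m-t}$. Two branches of $F^{-m}$ which agree
at $0$ coincide, so $G=g\circ p$. The number of remaining $G$ is estimated
by Lemma~\ref{l4}(ii).

The inequality in (\ref{e4}) is a consequence of Lemma~\ref{l4}(i). Counting
the elements of $\G_m$ gives
$q_m=\sum_{t(p)\le m}w_p\,q_{m-t(p)}+O(e^{-sm})$. We let $m\to\infty$ and
divide by $q$.
\end{proof}

\subsection{Cancellation for the system of letters}

Fix $\xi\in\R+i\Z$ with $|\xi|\ge1$. For a branch $g$ put
$\chi_g(z)=\chi_\xi(1/g'(z))$. Then
$\chi_{g\circ p}=(\chi_g\circ p)\,\chi_p$. Fix also arbitrary complex
numbers $u_p$ of modulus one, and define, for functions $\psi$ on $B$,
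$$M\psi(z)=\sum_{p\in\A}w_p\,u_p\,\chi_p(z)\,\psi(p(z)).$$
All constants below are independent of $\xi$ and of the $u_p$.

We identify a word $W=p_1\dots p_j$ with the map $p_1\circ\dots\circ p_j$,
and put $\|W\|=|W'(0)|$. The empty word is the identity. Since
$\epsilon\le1/100$, the Schwarz lemma and the Koebe theorem give
\begin{equation}\label{e5}
\|p\|\le\tfrac1{100},\qquad |p'(z)|\le\tfrac1{50},\qquad
|\N W(z)|\le5\qquad(z\in B)
\end{equation}
for all letters $p$ and words $W$. In particular
$|\log(W'(z)/W'(0))|\le5\epsilon$ on $B$. Adding a letter at either end of a
word divides $\|W\|$ by at least $50$.

Let $\Omega$ be the space of sequences $\omega=\omega_1\omega_2\dots$ of
letters. It carries the shift $\sigma$ and the product $\PP$ of the
probability weights $w_p$. The cylinder $[W]$ is the set of sequences which
begin with $W$. Put
$\pi\omega=\lim_j\omega_1\circ\dots\circ\omega_j(0)\in B$, so that
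$\pi(p\omega)=p(\pi\omega)$. For bounded functions on $\Omega$ put
$M_0H(\omega)=\sum_pw_pH(p\omega)$. Then
\begin{equation}\label{e6}
\int H_1\cdot M_0H_2\,d\PP=\int(H_1\circ\sigma)\,H_2\,d\PP .
\end{equation}

Let $\ell(p)=-\log\|p\|$. The spherical derivative of $F$ is bounded, so
$\ell(p)\le Ct(p)$. By (\ref{e4}) there is $a_0>0$ with
$\sum w_pe^{a_0\ell(p)}<\infty$. We fix $K$ so large that
\begin{equation}\label{e7}
\sum_pw_p\exp\big(a_0\,\ell(p)\,\mathbf 1_{\ell(p)>K}\big)\le e^{a_0/8}.
\end{equation}

A non-empty word $W$ is a {\em stopping word} if $\|W\|\le1/|\xi|$ and no
shorter non-empty prefix of $W$ satisfies this inequality. The cylinders of
the stopping words partition $\Omega$. If $p$ is the last letter of a
stopping word $W$, then by (\ref{e5})
\begin{equation}\label{e8}
e^{-1-\ell(p)}\le|\xi|\,\|W\|\le1 .
\end{equation}
We call the stopping word {\em tame} if $\ell(p)\le K$.

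We say that a function $H\colon\Omega\to(0,\infty)$ {\em dominates} $\psi$
if

\medskip\noindent
(a) $|\psi(\pi\omega)|\le H(\omega)$ and
$|\psi(\pi\omega)-\psi(z)|\le20|\xi|\,|\pi\omega-z|\,H(\omega)$ for all
$\omega\in\Omega$ and $z\in B$;

\medskip\noindent
(b) $H(\omega')\le e^{|\xi|\|V\|}H(\omega)$ for all words $V$ and all
$\omega,\omega'\in[V]$.

\begin{lemma}\label{l6}
There is $c>0$ with the following property. If $H$ dominates $\psi$ and $W$
is a tame stopping word, then there exist $a_W\in\{h_0,h_1\}$ and
$b_W\in\{h_0,h_1,h_2\}$ such that
$$|M\psi(\pi\omega)|\le M_0H(\omega)-c\,w\,H(a_W\omega)\qquad
\text{for all }\omega\in[Wb_W].$$
\end{lemma}

\begin{proof}
For $j=0,1$ put
$A_j(\omega)=u_{h_j}\chi_{h_j}(\pi\omega)\,\psi(h_j(\pi\omega))$. By (a), it
is enough to arrange that
\begin{equation}\label{e9}
|A_0(\omega)+A_1(\omega)|\le H(h_0\omega)+H(h_1\omega)-cH(a_W\omega)
\quad\text{on }[Wb_W].
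\end{equation}
Let $\omega,\omega'\in[W]$. Then $|\xi||\pi\omega-\pi\omega'|\le1$. By (a),
(b) and (\ref{e1}),
\begin{equation}\label{e10}
\begin{gathered}
|\psi(h_j(\pi\omega'))-\psi(h_j(\pi\omega))|
\le20\tau|\xi|\,|\pi\omega-\pi\omega'|\,H(h_j\omega),\\
e^{-\tau}\le H(h_j\omega')/H(h_j\omega)\le e^\tau .
\end{gathered}
\end{equation}

Suppose first that $|A_j(\omega)|\le H(h_j\omega)/2$ for some $j$ and some
$\omega\in[W]$. Then
$$|A_j(\omega')|\le(1/2+20\tau)e^\tau H(h_j\omega')
\le\tfrac34H(h_j\omega')$$
on all of $[W]$. So (\ref{e9}) holds with $a_W=h_j$, any $b_W$, and any
$c\le1/4$.

Suppose now that $|A_j(\omega)|>H(h_j\omega)/2$ on $[W]$ for both $j$. Put
$\theta=\arg(A_1/A_0)\in\R/2\pi\Z$. In the next three formulas the implied
constants depend only on $\kappa,Q_1,Q_2$. By (\ref{e10}) and the last
inequality in (\ref{e1}),
$$\theta(\omega')-\theta(\omega)=-\Re\big(\xi\kappa(\pi\omega'-\pi\omega)\big)
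+O\big(\tau|\xi||\pi\omega'-\pi\omega|\big).$$
Let $\omega\in[Wh_0]$ and $\omega'\in[Wh_i]$, where $i\in\{1,2\}$. By
(\ref{e1}), (\ref{e5}) and $\epsilon\le\tau$,
$$\pi\omega'-\pi\omega=W'(0)\Lambda^{-1}(Q_i+O(\tau)).$$
So with $v=\xi W'(0)/\Lambda$ we have $|v|\le\tau$ and
$$\theta(\omega')-\theta(\omega)=-\Re(\kappa vQ_i)+O(\tau|v|).$$
By Lemma~\ref{l1} there is $\gamma>0$, depending only on $\kappa,Q_1,Q_2$,
such that $|\Re(\kappa vQ_i)|\ge4\gamma|v|$ for at least one $i$. We choose
$\tau$ so small that the last error term is at most $2\gamma|v|$, and that
the whole right hand side has modulus at most $1$.

For this $i$, every value of $\theta$ on $[Wh_0]$ is at distance at least
$2\gamma|v|$ in $\R/2\pi\Z$ from every value on $[Wh_i]$. Hence on one of
these two cylinders, which we take as $[Wb_W]$, the distance from $\theta$
to $0$ is everywhere at least $\gamma|v|$. Since $W$ is tame, (\ref{e8})
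gives $\gamma|v|\ge\theta_0:=\gamma e^{-1-K}/|\Lambda|$. On this cylinder,
therefore,
$$|A_0+A_1|\le|A_0|+|A_1|-\tfrac12(1-\cos\theta_0)\min(|A_0|,|A_1|).$$
Let $a_W$ be one of $h_0,h_1$ for which $H(h_j\omega)$ is smaller at some
chosen point of $[W]$. By (\ref{e10}),
$H(a_W\omega)\le4\min(|A_0(\omega)|,|A_1(\omega)|)$ on $[W]$. So (\ref{e9})
holds for $c\le(1-\cos\theta_0)/8$.
\end{proof}

By (\ref{e5}) and (\ref{e8}) there is $c_1>0$ such that
$\|a_WWb_W\|\ge c_1/|\xi|$ for all tame stopping words. We decrease $c$ so
that $c\le\min(1/4,c_1/2)$.

\begin{lemma}\label{l7}
Suppose that $H$ dominates $\psi$. Let $\zeta$ be equal to $1-cw$ on the
union of the cylinders $[Wb_W]$ of Lemma~\ref{l6}, and to $1$ elsewhere.
Then $M\psi$ is dominated by a function $H^*$ with
$(H^*)^2\le\zeta\,M_0(H^2)$.
\end{lemma}

\begin{proof}
Let $\eta=1-c$ on the union of the cylinders $[a_WWb_W]$, and $\eta=1$
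elsewhere. Put $H^*=M_0(\eta H)$. By the Cauchy--Schwarz inequality,
$$(H^*)^2\le M_0(\eta^2)\,M_0(H^2)\le\zeta\,M_0(H^2).$$
The cylinders $[Wb_W]$ are disjoint, so Lemma~\ref{l6} says that
$|M\psi(\pi\omega)|\le H^*(\omega)$ on them. Elsewhere this holds because
$H^*=M_0H$.

By (\ref{e5}), the function $\chi_p$ has Lipschitz constant at most $5|\xi|$
on $B$. Also $H^*\ge\frac34M_0H$. Hence
$$|M\psi(\pi\omega)-M\psi(z)|
\le\big(5+\tfrac{20}{50}\big)|\xi||\pi\omega-z|\,M_0H(\omega)
\le20|\xi||\pi\omega-z|\,H^*(\omega).$$
This proves (a).

If $\eta$ is not constant on $[V]$, then $V$ is a prefix of one of the words
$a_WWb_W$, so $|\xi|\|V\|\ge c_1\ge2c\geq-\log(1-c)$. Thus $\eta$ satisfies
(b). It follows that the oscillation of $\log(\eta H)$ on $[pV]$ is at most
$2|\xi|\|pV\|\le|\xi|\|V\|$. So $H^*$ satisfies (b).
\end{proof}

Let $\|\psi\|_\xi$ be the larger of $\sup_B|\psi|$ and $|\xi|^{-1}$ times
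the Euclidean Lipschitz constant of $\psi$ on $B$.

\begin{lemma}\label{l8}
For all $k\geq 0$ we have
$\sup_B|M^k\psi|\le C|\xi|e^{-\delta k}\|\psi\|_\xi$.
\end{lemma}

\begin{proof}
We may assume that $\|\psi\|_\xi=1$, so that $H_0=1$ dominates $\psi$.
Lemma~\ref{l7} gives functions $H_t$ which dominate $M^t\psi$ and satisfy
$H_t^2\le\zeta_tM_0(H_{t-1}^2)$. Repeated use of (\ref{e6}) yields
\begin{equation}\label{e11}
\int H_k^2\,d\PP\le\int\prod_{t=1}^k\zeta_t(\sigma^t\omega)\,d\PP(\omega).
\end{equation}
Let $k\ge\max(1,\log|\xi|)$. We show that with high probability many of
these factors have a definite chance to be less than $1$.

For $1\le t\le k$ define $j(t)$ by the condition that
$\omega_{t+1}\dots\omega_{j(t)}$ is a stopping word. A stopping word has at
most $k$ letters, so $j(t)\le2k$. If $t<t'$ and $j(t)=j(t')=j$, then
(\ref{e8}) gives $e^{-1-\ell(\omega_j)}\le50^{-(t'-t)}$. So the number of
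$t$ with $j(t)=j$ is at most
$$1+\frac{1+\ell(\omega_j)}{\log50}\le\ell(\omega_j),$$
where we used $\ell\ge\log100$. Let $\mathcal E$ be the set of those values
$j$ of the function $j(t)$ for which $\ell(\omega_j)\le K$. Then
$$k\le K\,\#\mathcal E+\sum_{j=1}^{2k}\ell(\omega_j)\,
\mathbf 1_{\ell(\omega_j)>K}.$$
By (\ref{e7}) and Markov's inequality, the last sum exceeds $k/2$ with
probability at most $e^{-a_0k/2}e^{a_0k/4}$. Hence
\begin{equation}\label{e12}
\PP\big(\#\mathcal E<k/(2K)\big)\le e^{-a_0k/4}.
\end{equation}

For $j\in\mathcal E$ let $t_j$ be the smallest $t$ with $j(t)=j$. The word
$W=\omega_{t_j+1}\dots\omega_j$ is tame. Let $b_j$ be the letter $b_W$ which
was chosen in the construction of $\zeta_{t_j}$. Put $X_j=1-cw$ if
$j\in\mathcal E$ and $\omega_{j+1}=b_j$, and $X_j=1$ otherwise. For
$j\in\mathcal E$ we have $X_j=\zeta_{t_j}(\sigma^{t_j}\omega)$, and the
$t_j$ are distinct. So the integrand on the right of (\ref{e11}) is at most
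$\prod_{j\le2k}X_j$.

The event $j\in\mathcal E$ and the letter $b_j$ are determined by
$\omega_1,\dots,\omega_j$. Given these letters, the mean of $X_j$ is
$1-cw^2$ if $j\in\mathcal E$, and $1$ otherwise. Conditioning successively,
we obtain
$$\int(1-cw^2)^{-\#\mathcal E}\prod_{j\le2k}X_j\,d\PP=1 .$$
Together with (\ref{e11}) and (\ref{e12}) this gives
$$\int H_k^2\,d\PP\le(1-cw^2)^{k/(2K)}+e^{-a_0k/4}.$$

For $z\in B$, the point $\omega_1\circ\dots\circ\omega_k(z)$ is within
$2\epsilon\,50^{-k}$ of $\pi\omega$. By (a) and $|\xi|\le e^k$,
$$|M^{2k}\psi(z)|\le\int|M^k\psi(\omega_1\circ\dots\circ\omega_k(z))|\,d\PP
\le2\int H_k\,d\PP\le Ce^{-2\delta k}.$$
Since $M$ does not increase the supremum norm, the lemma follows for
exponents at least $2\log|\xi|+4$. For smaller exponents it is trivial,
provided that $\delta\le1/2$.
\end{proof}

\subsection{Sums over preimages}

For $x\in\C\setminus\V_n$ and a function $\varphi$ which vanishes near
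$\infty$, put
$$L_{n,\xi}\varphi(x)=\frac1{d^n}\sum_{f^n(y)=x}
\chi_\xi\big((f^n)'(y)\big)\,\varphi(y).$$

\begin{lemma}\label{l9}
There is $\delta_1>0$ such that
$$|L_{n,\xi}\varphi(x)|\le CR\,|\xi|\,e^{-\delta_1n}\|\varphi\|$$
whenever $|\xi|\ge1$, $x\in(J\cap\C)\setminus\V_n$, $R\geq1$, and
$\varphi(z)=0$ for $|z|\ge R$.
\end{lemma}

\begin{proof}
Assume that $\|\varphi\|=1$. For $z\in B$ put
$$U_m(z)=D^{-m}\sum_{g\in\G_m}\chi_g(z)\,\varphi(g(z)),$$
where a term is $0$ if $|g(z)|\ge R$. Clearly $|U_m|\le1$. Every $g\in\G_m$
is the identity or has image of diameter at most $\epsilon/4$, so its
spherical derivative is at most $1$ on $|z|\le1/2$. If $z\in B$ and
$|g(z)|\le R$, it follows that $g$ has no pole within distance $1/(4R)$ of
$z$. Then $|\N g(z)|\le16R$ by the Koebe theorem. Therefore
\begin{equation}\label{e13}
\|U_m\|_\xi\le16R\qquad\text{for all }m\geq0 .
\end{equation}
Lemma~\ref{l5} gives the renewal equation
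\begin{equation}\label{e14}
U_m=\sum_{t(p)\le m}w_p\,\chi_p\cdot(U_{m-t(p)}\circ p)+O(e^{-sm}).
\end{equation}

For a word $W$ let $t(W)$ be the sum of the $t(p)$, and $w_W$ the product of
the $w_p$, over its letters. Let $k=\lfloor c_2m\rfloor$. If $c_2>0$ is
small, then by (\ref{e4}) and Markov's inequality the $k$-letter words with
$t(W)>m/2$ have total weight at most $e^{-sm/8}$. We apply (\ref{e14}) $k$
times, and discard a term as soon as its word satisfies $t(W)>m/2$. The
discarded terms contribute at most $e^{-sm/8}$, and each application adds an
error $O(e^{-sm/2})$. So
$$U_m=\sum_{t\le m/2}\ \sum_{t(W)=t}w_W\,\chi_W\cdot(U_{m-t}\circ W)
+O(e^{-sm/8}),$$
where $W$ runs over words with $k$ letters. Let $M_\theta$ be the operator
$M$ with $u_p=e^{i\theta t(p)}$. The inner sum equals
$$\frac1{2\pi}\int_0^{2\pi}e^{-it\theta}M_\theta^kU_{m-t}\,d\theta .$$
By Lemma~\ref{l8} and (\ref{e13}) we conclude that
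\begin{equation}\label{e15}
\sup_B|U_m|\le CR|\xi|e^{-\delta m}.
\end{equation}

Now write $n=mN+n_0$ with $0\le n_0<N$. Choose $x_0$ uniformly in
$f^{-n_0}(x)$, and take a random backward orbit of $x_0$ under $F$. Then
$L_{n,\xi}\varphi(x)$ is the mean of $\chi_\xi((f^n)'(x_m))\varphi(x_m)$.
Condition on $x_0,\dots,x_t$, where $t\le m$ is a trial time. By the chain
rule, the orbits in which this trial survives until $m$ contribute
$U_{m-t}(x_t)$ times a number of modulus one. So Lemma~\ref{l4} gives
$$|L_{n,\xi}\varphi(x)|\le C\sum_{t=1}^me^{-st}\sup_B|U_{m-t}|+Ce^{-sm},$$
and the lemma follows from (\ref{e15}).
\end{proof}

\subsection{Completion of the proof of Theorems \ref{t1} and \ref{t3}}

We may assume that $n$ is large and that $\|\varphi\|=1$. Put
$r=\exp(-n\min(\delta_0,\delta_1)/14)$.

Divide the plane into half-open squares of side $r$. By averaging over
translations, we can place the grid so that the $2r^2$-neighborhood of its
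lines has $\mu$-measure at most $8r$. For a square $\Delta$ let $\Delta^*$
be the concentric disc of radius $\sqrt r$. We keep only the squares with
$$\Delta\subset\{|z|<1/r\},\qquad\mu(\Delta)\ge r^5,\qquad
\Delta^*\cap\V_n=\emptyset .$$
There are $O(r^{-4})$ of them. By (C), the complement of their union has
measure $O(nr^{\alpha/2})$.

For each such $\Delta$ take a function
$\varphi_\Delta\colon\bar\C\to[0,1]$ with $\|\varphi_\Delta\|\le Cr^{-4}$,
equal to $0$ within distance $r^2$ of the complement of $\Delta$, and to $1$
at distance at least $2r^2$ from it. Then
\begin{equation}\label{e16}
\sum_\Delta\int\varphi_\Delta\,d\mu=1-O(nr^{\alpha/2}).
\end{equation}
By (C) and $\mu(\Delta)\geq r^5$, there is a point $x_\Delta\in\Delta\cap J$
with
\begin{equation}\label{e17}
L_{n,0}\varphi_\Delta(x_\Delta)=\int\varphi_\Delta\,d\mu
+O(r^{-9}e^{-\delta_0n}).
\end{equation}

There are $d^n$ branches $g$ of $f^{-n}$ on $\Delta^*$. Consider those with
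$\varphi_\Delta(g(x_\Delta))>0$. Their images are disjoint, so at most one
has a pole. If $g$ has no pole and $|g'(x_\Delta)|>r^2$, then by the Koebe
one-quarter theorem its image contains the disc of radius $r^{5/2}/8$ about
$g(x_\Delta)\in\Delta$. Comparing areas, we see that there are $O(r^{-3})$
such branches.

For each of the remaining branches, the distortion theorem gives
$$\log\big(g'(z)/g'(x_\Delta)\big)=O(\sqrt r)\qquad(z\in\bar\Delta).$$
So $|g'|\le2r^2$ on $\bar\Delta$, and $g(\bar\Delta)$ lies within $3r^3<r^2$
of $g(x_\Delta)$. Thus $g$ maps $\bar\Delta$ into the interior of $\Delta$,
and has a fixed point $z_g\in\Rep_n\cap\Delta$. These points are all
distinct, and
$$\varphi(z_g)\,\chi_\xi(\lambda_n(z_g))
=\varphi(x_\Delta)\,\chi_\xi\big((f^n)'(g(x_\Delta))\big)
+O\big((1+|\xi|)\sqrt r\big).$$

Define $\vartheta\colon\Rep_n\to[0,1]$ by
$\vartheta(z_g)=\varphi_\Delta(g(x_\Delta))$, and $\vartheta=0$ at all other
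points. Put $\epsilon_n=nr^{\alpha/2}+r^{-13}e^{-\delta_0n}$; this is
exponentially small in $n$. By (\ref{e16}) and (\ref{e17}),
$$d^{-n}\sum_{x\in\Rep_n}\vartheta(x)
=\sum_\Delta\big(L_{n,0}\varphi_\Delta(x_\Delta)+O(r^{-3}d^{-n})\big)
=1+O(\epsilon_n).$$
But $\#\Rep_n\le d^n+1$. Hence
$d^{-n}\sum_{x\in\Rep_n}(1-\vartheta(x))=O(\epsilon_n)$, and we may insert
the weight $\vartheta$ in a sum over $\Rep_n$ at this cost. For every
$\xi\in\R+i\Z$ we obtain
\begin{equation}\label{e18}
\frac1{d^n}\sum_{x\in\Rep_n}\varphi(x)\chi_\xi(\lambda_n(x))
=\sum_\Delta\varphi(x_\Delta)\,L_{n,\xi}\varphi_\Delta(x_\Delta)
+O(\epsilon_n+|\xi|\sqrt r).
\end{equation}
If $|\xi|\ge1$, Lemma~\ref{l9} with $R=1/r$ shows that the sum on the right
is $O(r^{-9}|\xi|e^{-\delta_1n})=O(|\xi|r^5)$. This proves
Theorem~\ref{t3}.

For $\xi=0$, formulas (\ref{e16}), (\ref{e17}) and (\ref{e18}) give
\begin{equation}\label{e19}
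\frac1{d^n}\sum_{x\in\Rep_n}\varphi(x)=\int\varphi\,d\mu+O(\epsilon_n).
\end{equation}
In Theorem~\ref{t1} we may assume by linearity that $\varphi\ge0$. Let $\nu$
be the measure on $\R/2\pi\Z$ which puts the mass $d^{-n}\varphi(x)$ at
$\arg\lambda_n(x)$ for each $x\in\Rep_n$. Its total mass $|\nu|$ is given by
(\ref{e19}). By Theorem~\ref{t3}, its Fourier coefficients satisfy
$|\hat\nu(l)|\le Cle^{-\delta n}$ for $l\geq1$. The Erd\H os--Tur\'an
inequality \cite[Chapter 2]{KN} gives, for every integer $l_0\geq1$,
$$\Big|\nu(I)-\frac{|I|}{2\pi}|\nu|\Big|
\le C\Big(\frac{|\nu|}{l_0}+\sum_{l=1}^{l_0}\frac{|\hat\nu(l)|}{l}\Big)
\le C\Big(\frac1{l_0}+l_0e^{-\delta n}\Big).$$
The choice $l_0=\lceil e^{\delta n/2}\rceil$ proves Theorem~\ref{t1}.

\section{Multipliers on algebraic curves}

{\em Proof of Theorem~\ref{t2}.} Let $\delta$ be as in Theorem~\ref{t3}, and
put $h=2\pi/\lceil2\pi e^{\delta n/3}\rceil$. Let $\nu_n$ be the measure on
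the cylinder $\R\times\R/2\pi\Z$ which puts the mass $d^{-n}$ at
$(\log|\lambda_n(x)|,\arg\lambda_n(x))$ for each $x\in\Rep_n$. Its mass is
at most $2$. We claim that every square of side $h$ has $\nu_n$-measure at
most $Ch^2$.

The function $k(u)=2\big(\sin(u/2)/(u/2)\big)^2$ is at least $1$ on
$[-1,1]$, and its Fourier transform is bounded and supported in $[-1,1]$.
The indicator function of the square with center $(u_0,\theta_0)$ is bounded
by
$$\sum_{j\in\Z}k\Big(\frac{u-u_0}h\Big)\,
k\Big(\frac{\theta-\theta_0+2\pi j}h\Big).$$
By Fourier inversion, the measure of the square is at most
$$Ch^2\sum_{|l|\le1/h}\int_{|b|\le1/h}|\hat\nu_n(b,l)|\,db
\le Ch^2(1+h^{-3}e^{-\delta n})\le Ch^2 .$$
Here we used the trivial bound for $l=0$, $|b|<1$, and Theorem~\ref{t3} with
$\varphi=1$ for the other frequencies. This proves the claim.

The multipliers in question lie in an annulus $1<|z|\le e^{Cn}$. We cover it
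by cells which correspond to squares of side $h$, using $O(n/h)$ circles
centered at $0$ and $O(1/h)$ rays. After a small shift of the grid, none of
these circles and rays is contained in $\Gamma$. By B\'ezout's theorem, each
meets $\Gamma$ in at most $2m$ points. So $\Gamma$ meets the boundaries of
$O(mn/h)$ cells. Any other cell which meets $\Gamma$ contains a connected
component of $\Gamma$, and there are $O(m^2)$ components \cite{Mi1}. Hence
$$d^{-n}\#\{x\in\Rep_n:\lambda_n(x)\in\Gamma\}\le C(mnh+m^2h^2).$$
If $mh\le1$ the right hand side is at most $Cmnh$. If $mh>1$ the bound
$Cmnh$ is trivial. This proves Theorem~\ref{t2}.

\subsection{Sharpness}

\begin{example}
If $J$ lies in a circle, then all repelling multipliers are real, by the
argument of Fatou recalled in \cite{ES}. Now let $f$ be a Latt\`es map,
induced by $z\mapsto az+b$ on a torus. Except at the finitely many
postcritical points, $\lambda_n(x)$ is $a^n$ times a root of unity of order
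dividing $4$ or $6$; see \cite{Mi2}. So the conclusions of Theorems
\ref{t1}, \ref{t2} and \ref{t3} fail in both excluded cases.
\end{example}

The second example shows that the error in Theorem~\ref{t1} is in general no
better than exponential, and that for $d=2$ the number $\log d$ in
Corollary~\ref{c1} cannot be replaced by a smaller lower bound.

\begin{example}
Let $f_c(z)=z^2+c$ and fix $m\ge2$. The map $f_{-2}^m$ has $2^m$ intervals
of monotonicity in $[-2,2]$, each mapped onto $[-2,2]$. Let $I=[-a,a]$,
where $a<2$ is close to $2$. Then the interior of $I$ contains $2^m-2$
disjoint closed intervals which $f_{-2}^m$ maps diffeomorphically onto $I$.
This persists for $f_c$ when $c>-2$ is close to $-2$. Hence $f_c^{mj}$ has
at least $(2^m-2)^j$ real fixed points for every $j$. At most one cycle of
$f_c$ in $\C$ is non-repelling, so
$$\limsup_{n\to\infty}\frac1n\log\#\{x\in\Rep_n:\lambda_n(x)\in\R\}
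\ge\frac1m\log(2^m-2).$$
The right hand side tends to $\log2$ as $m\to\infty$.

On the other hand, $f_c$ satisfies the assumptions of Theorem~\ref{t1}. A
polynomial is not a Latt\`es map. The Julia set contains infinitely many
real points, so the only circle which could contain it is
$\R\cup\{\infty\}$. Let $\beta\in(1,2)$ be the larger fixed point. It is
repelling, and $-c=\beta(\beta-1)<\beta$. So the preimages
$\pm\sqrt{-\beta-c}$ of $-\beta$ belong to $J$ and are not real.
\end{example}

\begin{thebibliography}{99}
\bibitem{BE} W. Bergweiler and A. Eremenko, Meromorphic functions with
linearly distributed values and Julia sets of rational functions, Proc.
Amer. Math. Soc., 137 (2009) 2329--2333.
\bibitem{DDK} H. de Th\'elin, T.-C. Dinh and L. Kaufmann, Exponential
equidistribution of periodic points for endomorphisms of $\mathbb P^k$,
arXiv:2409.19787.
\bibitem{DS} T.-C. Dinh and N. Sibony, Dynamics in several complex
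variables: endomorphisms of projective spaces and polynomial-like mappings,
in: Holomorphic dynamical systems, Lecture Notes in Math. 1998, Springer,
2010, 165--294.
\bibitem{Do} D. Dolgopyat, On decay of correlations in Anosov flows, Ann. of
Math., 147 (1998) 357--390.
\bibitem{ES} A. Eremenko and S. van Strien, Rational maps with real
multipliers, Trans. Amer. Math. Soc., 363 (2011) 6453--6463;
arXiv:0810.2260.
\bibitem{GV} T. Gauthier and G. Vigny, Quantitative equidistribution of
periodic points for rational maps, arXiv:2505.02608.
\bibitem{HN} Y. M. He and H. Nie, Quantitative equidistribution of angles of
multipliers, arXiv:2012.14531.
\bibitem{Hu} V. Huguin, Rational maps with rational multipliers, J. \'Ec.
polytech. Math., 10 (2023) 591--599.
\bibitem{JX} Z. Ji and J. Xie, Homoclinic orbits, multiplier spectrum and
rigidity theorems in complex dynamics, Forum Math. Pi, 11 (2023) e11.
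\bibitem{JXZ} Z. Ji, J. Xie and G.-R. Zhang, Space spanned by characteristic
exponents, arXiv:2308.00289.
\bibitem{KN} L. Kuipers and H. Niederreiter, Uniform distribution of
sequences, Wiley, New York, 1974.
\bibitem{Ly} M. Lyubich, Entropy properties of rational endomorphisms of the
Riemann sphere, Ergodic Theory Dynam. Systems, 3 (1983) 351--385.
\bibitem{Mi1} J. Milnor, On the Betti numbers of real varieties, Proc. Amer.
Math. Soc., 15 (1964) 275--280.
\bibitem{Mi2} J. Milnor, On Latt\`es maps, in: Dynamics on the Riemann
sphere, Eur. Math. Soc., Z\"urich, 2006, 9--43.
\bibitem{OS} H. Oh and P. Sarkar, A dynamical proof of non-arithmeticity of
Jordan spectra, arXiv:2606.11528.
\bibitem{OW} H. Oh and D. Winter, Prime number theorems and holonomies for
hyperbolic rational maps, Invent. Math., 208 (2017) 401--440.
\bibitem{Ri} J. F. Ritt, Periodic functions with a multiplication theorem,
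Trans. Amer. Math. Soc., 23 (1922) 16--25.
\bibitem{SS} R. Sharp and A. Stylianou, Statistics of multipliers for
hyperbolic rational maps, arXiv:2010.15646.
\bibitem{SZ} A.-S. Sznitman and M. Zerner, A law of large numbers for random
walks in random environment, Ann. Probab., 27 (1999) 1851--1869.
\bibitem{SUZ} M. Szostakiewicz, M. Urba\'nski and A. Zdunik, Fine inducing
and equilibrium measures for rational functions of the Riemann sphere,
Israel J. Math., 210 (2015) 399--465.
\bibitem{TZ} M. Tsujii and Z. Zhang, Smooth mixing Anosov flows in dimension
three are exponentially mixing, Ann. of Math., 197 (2023) 65--158.
\bibitem{Zh} G.-R. Zhang, Multiplier lengths of rational maps and finitely
generated fields, arXiv:2612.16712.
\end{thebibliography}
\end{document}
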